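\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HF}{\mathsf{F}}
\newcommand{\mv}{\mathcal{V}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\reg}{L^\infty_{reg}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\HVS}{HVS}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\var}{var}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
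\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\title{Semicontinuity of the spectrum on open intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every open interval of length one is a semicontinuity domain for the spectrum under
arbitrary deformations of isolated hypersurface singularities, in all dimensions. This was known for
lower weight deformations of weighted homogeneous germs (Varchenko), while in general only the
half-open intervals were available (Steenbrink). We also refine the inequality by terms counting
Jordan blocks of the monodromy. For the spectrum at infinity we remove the irregularity term from
the inequalities of Borodzik and N\'emethi and extend them to arbitrary polynomials in any number
of variables. At infinity the open intervals require a correction by Jordan blocks, and we show by
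an example that it cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon(\CC^{n+1},0)\to(\CC,0)$ be an isolated hypersurface singularity with Milnor number
$\mu$. The monodromy and the mixed Hodge structure on the vanishing cohomology \cite{St1} single out
$\mu$ rational numbers in $(0,n+1)$, the spectrum $Sp(f)$. A set $I\subset\R$ is a
\emph{semicontinuity domain} if, whenever $f_0$ deforms to a function $f_t$ whose zero set has
singular points $x_i$, one has
\[|Sp(f_0)\cap I|\ \ge\ \sum_i|Sp(f_t,x_i)\cap I|.\]
Such inequalities are among the main obstructions to adjacency of singularities.

Arnold \cite{A} conjectured that half-lines are semicontinuity domains. Steenbrink \cite{St2},
building on work of Varchenko, proved this for all half-open intervals $(\alpha,\alpha+1]$.
Varchenko \cite{Var} obtained the open intervals $(\alpha,\alpha+1)$, but only for deformations of
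lower weight of weighted homogeneous germs. The statement for open intervals implies the one for
half-open intervals, and it gives a smaller bound when both $\alpha$ and $\alpha+1$ are spectral
numbers of $f_0$. Varchenko's bound for the number of nodes of a projective hypersurface uses exactly
this gain. To our knowledge the general case has remained open; see the survey \cite{vS}, and the
recent paper \cite{Kl}, where the missing statement leads to weaker bounds.

Borodzik and N\'emethi \cite{BN} studied semicontinuity for plane curves by means of
Tristram--Levine signatures. They treated three situations: local deformations, families of
polynomials, and the comparison of the singular points of a fiber of a polynomial with its spectrum
at infinity $Sp_\infty$. In the last one they proved
\[|Sp_\infty\cap(\alpha,\alpha+1)|+\Irr\ \ge\ \sum_i|Sp_i\cap(\alpha,\alpha+1)|,\]
where $\Irr$ is the irregularity of the regular link at infinity. The same error term appears in
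their theorem on families, and in all three situations finitely many values of $\alpha$ are excluded.
In higher dimensions, with tameness assumptions at infinity, N\'emethi and Sabbah \cite{NS} proved
semicontinuity of $Sp_\infty$ in families for half-open intervals, and Borodzik, N\'emethi and
Ranicki \cite{BNR} treated the three situations for the spectrum modulo $2$. Without tameness,
Maxim and Messina \cite{MM} recently proved semicontinuity of the Hodge numbers of the top cohomology
of the generic fiber. This corresponds to the intervals $(\alpha,\alpha+1]$ with $\alpha\in\Z$.

\vspace{2mm}

Our main result is that \emph{every open interval $(\alpha,\alpha+1)$ is a semicontinuity domain for
every deformation of an isolated hypersurface singularity} (Theorem~\ref{thm:open}). As an
application, the number of nodes into which an ordinary multiple point can split is at most the Arnold
number. For quadruple and quintuple points of surfaces this gives the optimal values $16$ and $31$,
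in place of the bounds $17$ and $32$ of \cite{Kl}.

The theorem of Steenbrink and ours are the two ends of a family of inequalities. Each Jordan block of
the monodromy contributes to the spectrum a \emph{segment} $\{\beta,\beta+1,\dots,\beta+k\}$. For a
segment $A$, let $r(A)$ be the number of blocks whose segment contains $A$. We prove that
\[\nu_{\alpha,A}:=|Sp\cap(\alpha,\alpha+1)|+r(A)\]
\emph{is semicontinuous whenever $A$ meets $\{\alpha,\alpha+1\}$} (Theorem~\ref{thm:blocks}).
The segments $\{\alpha+1\}$ and $\{\alpha\}$ give the half-open intervals, and long segments give the
open one.

\vspace{2mm}

At infinity the answer is different. For arbitrary polynomials in any number of variables, and for all
$\alpha$, \emph{the numbers $\nu_{\alpha,A}$ with $A\subset\{\alpha,\alpha+1\}$ satisfy both global
semicontinuity statements, with no error term} (Theorems~\ref{thm:family} and \ref{thm:fiber}).
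Here $Sp_\infty$ is taken on the top cohomology of the generic fiber. In particular $\Irr$ can be
deleted from the two theorems of \cite{BN}. On the other hand, a quartic in two variables shows that
both statements fail for all other segments $A$, and for the open interval itself. Thus the values of
$\alpha$ excluded in \cite{BN} can be admitted, but only with a correction by Jordan blocks.

\vspace{2mm}

Our proofs are Hodge theoretic. Following \cite{Var,St2}, we add a power of a new variable and pass to
a projective family. The number of spectral numbers in an open interval then becomes a Hodge number of
the non-unipotent part of a limit mixed Hodge structure, so we need a lower bound for the unipotent
part. For $f_0$, the unipotent part is determined by the cohomology of the singular fiber, by the local
invariant cycle theorem. The new step is to embed this cohomology in a limit taken with respect to both
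the deformation parameter and the smoothing parameter. There, hard Lefschetz forces the unipotent part
for $f_t$ to be at least as large.

\vspace{2mm}

The paper is organized as follows. Section 2 recalls spectra and limit mixed Hodge structures, and
contains a lemma on Jordan blocks of commuting operators. In Section 3 we express the spectrum at
infinity of a polynomial $F$ through the generic fiber of $F+z^d$, and we work out the quartic example.
The semicontinuity theorems are proved in Section 4.

Spectral numbers are always counted with multiplicity. We assume $n\ge1$; a germ in one variable is
reduced to this case by adding a square.

\section{Spectra and limit mixed Hodge structures}

In \ref{ss:sp} we define the invariants $\nu_{\alpha,A}$, and in \ref{ss:cover} we recall how they are
read from a cyclic cover. Subsection \ref{ss:strings} contains the linear algebra behind the local
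theorems, and \ref{ss:deg} lists the facts on degenerations to which it will be applied.

We write $\HF$ for Hodge filtrations and $\Gr^p$ for $\Gr^p_{\HF}$. We also use the term mixed Hodge
structure (MHS) for an eigenspace of commuting automorphisms of finite order of a MHS. The functors
$\Gr^p$ and $\Gr^p\Gr^W_{p+q}$ are exact, and $h^{p,q}$ is the dimension of the latter. If $T$ is a
monodromy operator on $H$, then $H_\lambda$ is its generalized $\lambda$-eigenspace,
$H_{\ne1}=\bigoplus_{\lambda\ne1}H_\lambda$, and $N$ is the logarithm of its unipotent part.

\subsection{The spectrum and the Jordan blocks}\label{ss:sp}
Let $H$ be either the vanishing cohomology of an isolated singularity $f$ in $n+1$ variables
\cite{St1}, or the limit for $s\to\infty$ of $H^n(F^{-1}(s))$, where $F\colon\CC^{n+1}\to\CC$ is a
non-constant polynomial \cite{SZ,Sa}. In both cases $T$ is the parallel transport along a
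counterclockwise circle in the target. For $\beta\in\R$ put
\[C_\beta=\Gr^{\lfloor n+1-\beta\rfloor}H_{\exp(-2\pi i\beta)}.\]
The operator $N$ induces maps $C_\beta\to C_{\beta+1}$.

\begin{definition}
The \emph{spectrum}, denoted by $Sp(f)$ or $Sp_\infty(F)$, contains $\beta$ with multiplicity
$\dim C_\beta$. For a segment $A=\{\beta,\dots,\beta+k\}$, $k\ge0$, let $r(A)$ be the rank of
$N^k\colon C_\beta\to C_{\beta+k}$, and set
\[\nu_{\alpha,A}=|Sp\cap(\alpha,\alpha+1)|+r(A).\]
We write $\nu_{\alpha,A}(f)$ in the local case, and $r^\infty(A)$, $\nu^\infty_{\alpha,A}(F)$ at
infinity.
\end{definition}

This is the normalization of \cite{BN}. For a weighted homogeneous polynomial with an isolated
singularity the two spectra agree. Note that
\[\nu_{\alpha,\{\alpha+1\}}=|Sp\cap(\alpha,\alpha+1]|,\qquad
\nu_{\alpha,\{\alpha\}}=|Sp\cap[\alpha,\alpha+1)|.\]

\subsection{Adding a power of a new variable}\label{ss:cover}
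To a rational number $\alpha$ we attach the following data.
\begin{itemize}
\item If $\alpha\notin\Z$, choose $d$ with $d\alpha\in\Z$. Put $m=n+1$ and $g=f+z^d$, and write
$\alpha=m-p-\theta$ with $p\in\Z$ and $\theta=j/d\in(0,1)$. The group $\mu_d$ acts on the variable
$z$, and $\chi$ is the character by which it acts on the function $z^j$.
\item If $\alpha\in\Z$, put $m=n$, $g=f$ and $p=m-\alpha$. The group and $\chi$ are trivial.
\end{itemize}
In both cases the fibers of $g$ have dimension $m$.

\begin{lemma}\label{lem:TS}
Let $V$ be the $\chi$-eigenspace of the vanishing cohomology of $g$. Then
\[\Gr^pV_{\ne1}\cong\bigoplus_{\alpha<\beta<\alpha+1}C_\beta(f),\qquad
\Gr^{p-k}V_1\cong C_{\alpha+1+k}(f)\quad(k\in\Z),\]
and the latter isomorphisms respect $N$ up to non-zero constants. In particular
\[\dim\Gr^pV=\nu_{\alpha,\{\alpha+1\}}(f),\qquad
\dim\Gr^p\im(T-1)=\nu_{\alpha,\{\alpha,\alpha+1\}}(f).\]
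\end{lemma}

\begin{proof}
For $\alpha\in\Z$ this is the definition. Otherwise it is the equivariant Sebastiani--Thom formula used
in \cite{Var,St2}. By \cite[\S\S7--8]{SS}, the $C_\beta(f)$ are the graded pieces of a filtration on
$\Omega_f=\Omega^{n+1}/df\wedge\Omega^n$, and $N$ corresponds to multiplication by $f$. The
$\chi$-eigenspace of $\Omega_g$ is $\Omega_f\wedge z^{j-1}dz$, with the filtration shifted by $\theta$,
and $z^d$ acts on it by zero. So $C_\beta(f)\cong C_{\beta+\theta}(g)_\chi$. It remains to note that
$\Gr^pV$ collects the spectral numbers of $g$ in $(m-p,m-p+1]$, and that
$\im(T-1)=V_{\ne1}\oplus NV_1$.
\end{proof}

\subsection{Strings}\label{ss:strings}
Let $N$ be an endomorphism of type $(-1,-1)$ of a MHS $H$. The graded $\CC[N]$-module
$\bigoplus_p\Gr^pH$ is a direct sum of cyclic graded modules. Each summand is one-dimensional in the
degrees of an interval of integers, and zero in the others. We call these intervals, counted with
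multiplicity, the \emph{strings} of $(H,N)$. The number of strings containing $[a,b]$ is the rank of
$N^{b-a}\colon\Gr^bH\to\Gr^aH$.

We say that $N$ is \emph{Lefschetz with center $w$} if $N^k\colon\Gr^W_{w+k}H\to\Gr^W_{w-k}H$ is
bijective for all $k\ge0$. In an exact sequence $0\to H'\to H\to H''\to0$ compatible with $N$, if two
terms have this property then so does the third.

\begin{lemma}\label{lem:strings}\
\begin{itemize}
\item[(a)] If $N$ is Lefschetz with center $w$, then the strings of $(H,N)$ are the intervals
$[a,w-b]$, $a+b\le w$, with multiplicities
\[h^{a,b}(\ker N)=h^{a,b}(H)-h^{a-1,b-1}(H).\]
\item[(b)] Let $N_1,N_2$ be commuting endomorphisms of type $(-1,-1)$, and let $L$ be the weight
filtration of the nilpotent operator $N_2$, centered at $w$. Assume that $N_1$ is Lefschetz with center
$l$ on $\Gr^L_lH$ for every $l$. Let $I\subset\ker N_1\cap\ker N_2$ be a sub-MHS, and form a list in
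which $[a,w-b]$ occurs $h^{a,b}(I)$ times. Then every member of the list is a union of strings of
$(H,N_2)$, and these can be chosen so that no string is used for two members.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Deligne's bigrading splits $\HF$ and $W$, and $N$ has bidegree $(-1,-1)$. In the Lefschetz
decomposition, a vector of $\ker N$ of type $(a,b)$ is the bottom of a Jordan block of size $w-a-b+1$.
This block occupies the Hodge degrees $a,\dots,w-b$.

(b) For $k\ge0$ consider the MHS
\[B_k=\frac{\ker N_2\cap\im N_2^k}{\ker N_2\cap\im N_2^{k+1}}
=\ker\big(N_2\colon\Gr^L_{w-k}H\to\Gr^L_{w-k-2}H(-1)\big).\]
The string $[c,c+k]$ of $(H,N_2)$ has multiplicity $\dim\Gr^cB_k$. The map on the right is onto, so
$N_1$ is Lefschetz with center $w-k$ on $B_k$. Moreover $\Gr^L_{w-k}I$ is a sub-MHS of $B_k$ killed by
$N_1$. By (a), the interval $[a,w-k-b]$ occurs at least $h^{a,b}(\Gr^L_{w-k}I)$ times as a string of
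$(B_k,N_1)$. Each occurrence accounts for one string $[c,c+k]$ of $(H,N_2)$ for every $c$ with
$a\le c\le w-k-b$, and the union of these is $[a,w-b]$. Finally,
$h^{a,b}(I)=\sum_{k\ge0}h^{a,b}(\Gr^L_{w-k}I)$.
\end{proof}

\subsection{Degenerations in one and two parameters}\label{ss:deg}
The following facts are functorial, so they also hold for the eigenspaces of a finite group acting on
the fibers.

\vspace{1mm}

(D1) (\cite{Sch}, \cite[Chapter 11]{PS}) Consider a projective family over a disc, smooth over the
punctured disc, with central fiber $Y$. Let $H$ be the limit MHS on $H^m$. The numbers $\dim\Gr^pH$ are
those of a smooth fiber, $N$ is Lefschetz with center $m$, and the specialization $H^m(Y)\to H$ is a
morphism of MHS. The total space may be singular here.

\vspace{1mm}

(D2) (\cite[\S\S3--4]{St1}, \cite[6.2.9]{BBD}) Assume in addition that the total space is smooth, and
that $Y$ has dimension $m\ge1$ and isolated singularities. Let $V$ be the direct sum of their vanishing
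cohomologies. There is a $T$-equivariant exact sequence of MHS
\[0\to H^m(Y)\to H\to V\to H^{m+1}(Y),\]
where $T$ acts trivially on the cohomology of $Y$. The image of $H^m(Y)$ is $\ker(T-1)$ (the local
invariant cycle theorem). On $V_1$ the operator $N$ is Lefschetz with center $m+1$.

\vspace{1mm}

(D3) Consider a smooth projective family over a product of two punctured discs with coordinates
$(t,u)$, and let $T_1,T_2$ be the monodromies on $H=H^m$. After a base change $t=t_1^e$, $u=u_1^e$ they
become unipotent, with logarithms $N_1,N_2$. By the nilpotent orbit theorem \cite[(4.12)]{Sch}, the
Hodge filtration twisted by
\[\exp\big(-(N_1\log t_1+N_2\log u_1)/2\pi i\big)\]
extends to a holomorphic family of filtrations $\HF(t_1,u_1)$ of $H$ over the whole bidisc. For
$t_1\ne0$, $\HF(t_1,0)$ is the limit Hodge filtration for $u\to0$ with $t$ fixed, up to an automorphism
$\exp(cN_1)$. The filtration $\HF(0,0)$ is the limit along the diagonal $t_1=u_1$, whose monodromy has
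logarithm $N_1+N_2$.

Multiplying $u_1$ by $e^{2\pi i/e}$ transforms $\HF(t_1,u_1)$ by the semisimple part $T_2^{ss}$ of
$T_2$. Hence $T_2^{ss}$ preserves $\HF(t_1,0)$ for all $t_1$, and it is an automorphism of the limit MHS
along the diagonal. By Cattani and Kaplan \cite[Theorem 3.3]{CK}, $N_1$ and $N_2$ have type $(-1,-1)$ on
this MHS and satisfy the assumption of Lemma~\ref{lem:strings}(b) with $w=m$.

\section{The spectrum at infinity and cyclic covers}

In this section we prove a global analogue of the last two formulas of Lemma~\ref{lem:TS}. For tame
polynomials the first formula is essentially contained in \cite[\S4]{NS}. Here $F$ is any non-constant
polynomial in $n+1$ variables.

\subsection{Basic definitions}\label{ss:basic}
We use mixed Hodge modules \cite{Sa}, and write $\mh^k$ for the cohomology of a complex of such modules.
If $\Phi$ is an affine morphism and $M$ is a module, then $\mh^k\Phi_*M=0$ for $k>0$ (Artin vanishing).
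In particular, a module on $\CC$ has hypercohomology only in degrees $-1$ and $0$, and $H^0(\CC,\cdot)$
is right exact. Put
\[M_F=\mh^0F_*\Q[n+1].\]
Outside a finite set $\Sigma\subset\CC$, the map $F$ is a locally trivial fibration and $M_F=\mv[1]$,
where $\mv$ is the admissible variation of MHS with fibers $H^n(F^{-1}(s))$.

\begin{lemma}\label{lem:acyclic}
One has $H^*(\CC,M_F)=0$. For every $c\in\CC$, the map $\can\colon\psi_cM_F\to\varphi_cM_F$ from nearby
to vanishing cycles is onto.
\end{lemma}

\begin{proof}
The perverse Leray spectral sequence of $F$ has only two adjacent columns, so it degenerates. Hence
$H^{-1}(\CC,M_F)$ and $H^0(\CC,M_F)$ are subquotients of $H^n(\CC^{n+1})$ and $H^{n+1}(\CC^{n+1})$, which
vanish. The cokernel of $\can$ is the largest quotient of $M_F$ supported at $c$. It is zero because
$H^0(\CC,\cdot)$ is right exact.
\end{proof}

Fix $\alpha\in\Q$ and take $m,p,\chi$ from \ref{ss:cover}. Put $G=F+z^d$ if $\alpha\notin\Z$, and $G=F$
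otherwise. For generic $c$ define
\[E=H^m(G^{-1}(c))_\chi,\qquad K=\sum_h\im(h-1)\subset E,\]
where $h$ runs over the monodromy group of $G$. Thus $E/K$ is the largest constant quotient of the local
system $E$. By the theorem of the fixed part \cite{SZ}, applied to the dual of $E$, the subspaces $K$
form a subvariation of MHS. Dimca and N\'emethi \cite[Theorem 3.1]{DN} showed that a homology class of
the generic fiber of a polynomial which is fixed by the monodromy at infinity $T_G$ is fixed by the whole
monodromy group. Dually,
\begin{equation}\label{eq:K}
K=\im(T_G-1|_E).
\end{equation}

\subsection{The Hodge numbers of $E$ and $K$}

\begin{proposition}\label{prop:EK}
With the above notation,
\[\dim\Gr^pE=\nu^\infty_{\alpha,\{\alpha+1\}}(F),\qquad
\dim\Gr^pK=\nu^\infty_{\alpha,\{\alpha,\alpha+1\}}(F).\]
\end{proposition}

\begin{proof}
If $\alpha\in\Z$, pass to the limit at infinity and use \eqref{eq:K}. So let $\alpha=m-p-\theta\notin\Z$.

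Let $\mv^\gamma$ be Deligne's extension of $\mv$ to $\PP^1$ whose residues have eigenvalues in $[0,1)$ at
the points of $\Sigma$, and in $[\gamma,\gamma+1)$ at $\infty$. For $0\le\gamma<1$, the quotient
$H^\gamma=\mv^\gamma/\mv^{>\gamma}$ is the eigenspace of the limit at infinity for the eigenvalue
$e^{2\pi i\gamma}$. Therefore
\begin{equation}\label{eq:Cgamma}
\Gr^qH^\gamma=C_{m-q-\gamma}(F).
\end{equation}

Take a generic $c\notin\Sigma$, and set $\rho(z)=c-z^d$ and $M'=\rho^*M_F$. The projection of $G^{-1}(c)$
to the $z$-line is the pullback of $F$ by $\rho$. The map $\rho$ is \'etale outside $z=0$, and $F$ is a
locally trivial fibration near $c$. So base change and Artin vanishing give $E=H^0(\CC,M')_\chi$. The
group $H^{-1}(\CC,M')$ injects into the stalk at $z=0$, where $\mu_d$ acts trivially. The same holds for
the dual of $M'$. Hence
\begin{equation}\label{eq:van}
H^{-1}(\CC,M')_\chi=0,\qquad H^1_c(\CC,M')_\chi=0.
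\end{equation}

\vspace{1mm}

\emph{The space $E$.} We compute by Riemann--Roch, as is done for middle convolutions in \cite{DS}.
Write $e^p(\cdot)=\sum_k(-1)^k\dim\Gr^pH^k(\cdot)$. By \eqref{eq:van} and Lemma~\ref{lem:acyclic},
\[\dim\Gr^pE=e^p(\CC,M')_\chi-e^p(\CC,M_F).\]
A complex supported on $\Sigma$ contributes equally to both terms, because $\mu_d$ acts freely on
$\rho^{-1}(\Sigma)$. So we may replace $M_F$ by the direct image of $\mv[1]$ from $B=\CC\setminus\Sigma$.
The point $z=0$ does not contribute to the $\chi$-eigenspace, and we get
\begin{equation}\label{eq:diff}
\dim\Gr^pE=e^p(B,\mv)-e^p(B\setminus\{c\},\mv\otimes\mathcal L).
\end{equation}
Here $\mathcal L$ is the $\chi$-eigenspace of $\rho_*\CC$. It has type $(0,0)$, and its flat bundle is
generated by $z^j=(c-s)^\theta$.

The Hodge filtration on $H^*(B,\mv)$ is computed by the logarithmic de Rham complex of $\mv^0$, and its
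spectral sequence degenerates \cite{SZ,Sa}. With $\mg^q=\Gr^q\mv^0$ and $S=\Sigma\cup\{\infty\}$, this
gives
\[e^p(B,\mv)=\eu(\mg^p)-\eu\big(\mg^{p-1}\otimes\Omega^1(\log S)\big),\]
where $\eu$ is the Euler characteristic of a coherent sheaf on $\PP^1$. The section $z^j$ has exponent
$\theta$ at $c$ and $-\theta$ at $\infty$. So the corresponding extension of $\mv\otimes\mathcal L$ is
$\mv^\theta\otimes z^j$. In the last formula we thus have to replace $S$ by $S\cup\{c\}$, and $\mg^q$ by
a subsheaf of colength $\sum_{\gamma<\theta}\dim\Gr^qH^\gamma$. The rank of $\mg^{p-1}$ is
$\sum_\gamma\dim\Gr^{p-1}H^\gamma$, so \eqref{eq:diff} becomes
\[\dim\Gr^pE=\sum_{0\le\gamma<\theta}\dim\Gr^pH^\gamma+\sum_{\theta\le\gamma<1}\dim\Gr^{p-1}H^\gamma.\]
By \eqref{eq:Cgamma}, the two sums count the spectral numbers in $(\alpha,m-p]$ and in $(m-p,\alpha+1]$.

\vspace{1mm}

\emph{The space $K$.} Restriction to a punctured neighbourhood of $z=\infty$ gives an exact sequence of
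MHS
\[E\to Q\to H^1_c(\CC,M')_\chi,\qquad
Q=H^1(\{|z|>R\},\rho^*\mv)_\chi=(H^\theta/NH^\theta)(-1).\]
By \eqref{eq:van} the first map is onto. Let $c$ vary in a disc containing all bifurcation values of $G$,
and take $R$ large. Then the spaces $Q$ form a local system on the entire disc, which is constant. Hence
$E\to Q$ factors through $E/K$.

This applies to each non-trivial character of $\mu_d$, and the invariant part of $H^m(G^{-1}(c))$ is
$H^m(\CC^{n+1})=0$. By N\'emethi's global Sebastiani--Thom theorem \cite{Ne}, the generic fiber of $G$ is
homotopy equivalent to the join of the generic fibers of $F$ and $z^d$, and $T_G$ is the tensor product
of their monodromies at infinity. Together with \eqref{eq:K} this gives
\[\sum_{\chi\ne1}\dim E/K=\sum_{\lambda^d=1,\ \lambda\ne1}\dim\coker(T_F-\lambda)=\sum_{\chi\ne1}\dim Q.\]
So $E/K\cong Q$ for every $\chi\ne1$. By \eqref{eq:Cgamma}, $\Gr^pQ=C_{\alpha+1}/NC_\alpha$. Subtracting
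its dimension from $\dim\Gr^pE$ gives the second formula.
\end{proof}

\subsection{An example}\label{ss:example}
Consider the polynomial
\[F=x^2y^2-6xy+4x+4y.\]
It is convenient and Newton non-degenerate, hence tame. In the coordinates $v=xy$, $w=4(x-y)$, the fiber
$F=c$ is the curve
\[w^2=(v^2-6v-c)^2-64v.\]
For generic $c$ it has genus one and two points at infinity. These points are not permuted by the
monodromy, and they contribute the spectral number $1$. Put $v=c^{1/2}v'$ and $w=cw'$. For $c\to\infty$
the curve degenerates to $w'^2=(v'^2-1)^2$, two rational curves meeting in two nodes. So the monodromy has
a Jordan block of size two. Since $dv/w=c^{-1/2}dv'/w'$, its eigenvalue is $-1$. Therefore
\[Sp_\infty(F)=\{\tfrac12,1,\tfrac32\},\qquad r^\infty(\{\tfrac12,\tfrac32\})=1.\]

On the other hand,
\[F(1+a+b,1+a-b)=3+4a^3+4b^2+a^4-4ab^2-2a^2b^2+b^4.\]
So the fiber $F=3$ has an ordinary cusp, with spectrum $\{\frac56,\frac76\}$. Substitute $a=t^2\xi$ and
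$b=t^3\eta$, subtract $3$ and divide by $t^6$. We obtain the family
\[F_t=4\xi^3+4\eta^2+t^2(\xi^4-4\xi\eta^2)-2t^4\xi^2\eta^2+t^6\eta^4,\]
with $Sp_\infty(F_0)=\{\frac56,\frac76\}$ and $Sp_\infty(F_t)=\{\frac12,1,\frac32\}$ for $t\ne0$.

\section{Semicontinuity results}

We treat the three situations of \cite{BN} in turn: deformations of a germ in \ref{ss:local} and
\ref{ss:blocks}, families of polynomials in \ref{ss:family}, and the singular points of a fiber in
\ref{ss:fiber}. The last subsection returns to plane curves and their links.

\subsection{Semicontinuity of the local spectrum}\label{ss:local}
Let $f_t$, $t\in(\CC,0)$, be a holomorphic deformation of an isolated singularity
$f_0\colon(\CC^{n+1},0)\to(\CC,0)$. Fix a Milnor ball of $f_0$. For small $t\ne0$, let $x_i$ be the
singular points of $f_t^{-1}(0)$ in this ball.

\begin{theorem}\label{thm:open}
For every $\alpha\in\R$ and all sufficiently small $t\ne0$,
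\[|Sp(f_0)\cap(\alpha,\alpha+1)|\ \ge\ \sum_i|Sp(f_t,x_i)\cap(\alpha,\alpha+1)|.\]
\end{theorem}

\begin{proof}
Spectral numbers are rational, so for irrational $\alpha$ this is Steenbrink's theorem \cite{St2}. Let
$\alpha\in\Q$. Choose $d\ge\mu+2$ with $d\alpha\in\Z$, where $\mu=\mu(f_0)$, and take $m,p,\chi$ from
\ref{ss:cover}.

\vspace{1mm}

\emph{Step 1. A projective family.} Let $P_0$ be the sum of the $(\mu+1)$-jet of $f_0$ and a generic
combination of the monomials of degrees $\mu+2,\dots,d$. By finite determinacy, the germ of $P_0$ at the
origin is right equivalent to $f_0$. By Bertini's theorem, the projective closure of $\{P_0=0\}$ is smooth
outside the origin and transverse to the hyperplane at infinity. The Milnor algebra has a basis of
monomials $m_1=1,m_2,\dots,m_\mu$ of degree less than $d$, and these define a right versal unfolding of
$P_0$. So after a change of coordinates depending on $t$, we may assume that $f_t$ is the germ of a
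polynomial $P_t=P_0+\sum a_k(t)m_k$, with $a_k$ holomorphic and $a_k(0)=0$.

Put $G_t=P_t+z^d$ if $\alpha\notin\Z$, and $G_t=P_t$ otherwise. Let $Y_{t,s}\subset\PP^{m+1}$ be the
closure of $\{G_t=s\}$. It is smooth at infinity. For small $t$, the singular points of $Y_{t,0}$ are
exactly those given by the points $x_i$, or by the origin if $t=0$.

For fixed $t$, the family $s\mapsto Y_{t,s}$ has a smooth total space. Let $H(t)$ be the $\chi$-eigenspace
of its limit MHS on $H^m$ for $s\to0$, and let $V(t)$ be the $\chi$-eigenspace of its vanishing
cohomology. By (D1), the number $h=\dim\Gr^pH(t)$ does not depend on $t$. By (D2),
$H(t)_{\ne1}\cong V(t)_{\ne1}$. So Lemma~\ref{lem:TS} gives, for all small $t$ including $t=0$,
\begin{equation}\label{eq:count}
\sum_i|Sp(f_t,x_i)\cap(\alpha,\alpha+1)|=h-\dim\Gr^pH(t)_1.
\end{equation}
We have to show that $\dim\Gr^pH(t)_1\ge\dim\Gr^pH(0)_1$.

\vspace{1mm}

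\emph{Step 2. The value at $t=0$.} Put $I=H^m(Y_{0,0})_\chi$. By (D2), $I$ is isomorphic as a MHS to the
kernel of $N$ on $H(0)_1$. By Lemma~\ref{lem:strings}(a),
\begin{equation}\label{eq:zero}
\text{the strings of $H(0)_1$ are the $[a,m-b]$, with multiplicities $h^{a,b}(I)$.}
\end{equation}

\vspace{1mm}

\emph{Step 3. The limit in two parameters.} Let $D(t,s)$ be the discriminant of $Y_{t,s}$. It is
holomorphic and not identically zero. Write $D=s^lD_1$, where $D_1(t,0)$ is $t^{\kappa-1}$ times a unit
for some $\kappa\ge1$. Then $D_1(t,t^\kappa u)$ is $t^{\kappa-1}$ times a unit near $(t,u)=(0,0)$. Hence
the family $Y_{t,t^\kappa u}$ is smooth over a product of two small punctured discs, and (D3) applies to it.

Let $H^\circ$ be the subspace of its $m$-th cohomology on which the group acts by $\chi$ and $T_2^{ss}$
acts trivially. The projector onto $H^\circ$ preserves the holomorphic family of filtrations $\HF(t_1,0)$.
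So the graded pieces of $H^\circ$ have dimensions independent of $t_1$. For $t_1\ne0$, the filtered space
$H^\circ$ is isomorphic to $H(t)_1$. For $t_1=0$ it is a direct summand of the limit MHS along the
diagonal, and from now on $H^\circ$ denotes this MHS. Thus
\begin{equation}\label{eq:corner}
\dim\Gr^pH(t)_1=\dim\Gr^pH^\circ\qquad(t\ne0),
\end{equation}
and $N_1+N_2$ is Lefschetz with center $m$ on $H^\circ$.

\vspace{1mm}

\emph{Step 4. The comparison.} The central fiber of the diagonal family is $Y_{0,0}$. By (D1), its
specialization map is a morphism of MHS. Topologically this map is described as follows. For a small ball
$U$ in the $(t,s)$-plane, the union of the $Y_{t,s}$ over $U$ has the same cohomology as $Y_{0,0}$.
Restriction to the fibers therefore defines a morphism from the constant local system $H^m(Y_{0,0})$ to the
local system $H^m(Y_{t,s})$ on $U\setminus\{D=0\}$. Its image is invariant under all monodromies, in
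particular under $T_1$ and $T_2$. It is injective at the points $(0,s)$ by (D2), hence everywhere, since
$U\setminus\{D=0\}$ is connected. We obtain an embedding of MHS
\begin{equation}\label{eq:embed}
I\hookrightarrow\ker N_1\cap\ker N_2\subset H^\circ.
\end{equation}
Now apply Lemma~\ref{lem:strings}(a) to $(H^\circ,N_1+N_2)$, and use \eqref{eq:zero}:
\[\dim\Gr^pH^\circ=\sum_{a\le p\le m-b}h^{a,b}\big(\ker(N_1+N_2)\big)
\ge\sum_{a\le p\le m-b}h^{a,b}(I)=\dim\Gr^pH(0)_1.\]
By \eqref{eq:count} and \eqref{eq:corner}, this proves the theorem.
\end{proof}

For $n=1$ and $x\in[0,1]$, the set $Sp\setminus[x,x+1]$ is the part of the spectrum lying in
$(x-1,x)\cup(x+1,x+2)$. So both inequalities of \cite[Proposition 4.1.1]{BN} hold without the assumption on
the Alexander polynomial.

\begin{corollary}\label{cor:nodes}
Let $f_0$ be an ordinary point of multiplicity $\ell\ge2$ in $n+1$ variables. In any deformation, the number
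of nodes of $f_t^{-1}(0)$ is at most the Arnold number
\[\Big|\Big\{k\in\{1,\dots,\ell-1\}^{n+1}\colon\
\tfrac{(n+1)\ell}{2}-\ell+1<\textstyle\sum k_i\le\tfrac{(n+1)\ell}{2}\Big\}\Big|.\]
\end{corollary}

\begin{proof}
The germ $f_0$ is a $\mu$-constant deformation of the Fermat germ, so its spectrum consists of the numbers
$\sum k_i/\ell$. Apply Theorem~\ref{thm:open} with $\alpha+1=(\lfloor(n+1)\ell/2\rfloor+1)/\ell$. The
interval $(\alpha,\alpha+1)$ contains $(n+1)/2$, the spectral number of a node.
\end{proof}

For $n=2$ and $\ell=4,5$ the bounds are $16$ and $31$. They are attained by constructions of Ciliberto and
Galati \cite{CG}; see the discussion in \cite[\S2]{Kl}.

\begin{example}
Theorem~\ref{thm:open} is not a formal consequence of the inequalities for half-open intervals. The surface
singularity $T_{2,3,7}$ has the spectrum $1+\{0,\frac12,\frac13,\frac23,\frac17,\dots,\frac67,1\}$. The
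configuration $E_8+A_2$ has the spectrum $1+\frac1{30}\{1,7,10,11,13,17,19,20,23,29\}$. For $k\le10$, the
$k$-th smallest number of the first list does not exceed that of the second, and both lists are symmetric.
So all half-open inequalities hold. But the interval $(1,2)$ contains $9$ numbers of the first list and $10$
of the second.

The theorem does not extend to closed intervals. The germ $x^3+y^7$ has $10$ spectral numbers in
$[\frac12,\frac32]$, while its deformation $x^3+y^7+tx^2y^2$ has $11$.
\end{example}

\subsection{Semicontinuity and Jordan blocks}\label{ss:blocks}
We keep the notation of \ref{ss:local}.

\begin{theorem}\label{thm:blocks}
Let $A$ be a segment which meets $\{\alpha,\alpha+1\}$. For all sufficiently small $t\ne0$,
\[\nu_{\alpha,A}(f_0)\ \ge\ \sum_i\nu_{\alpha,A}(f_t,x_i).\]
\end{theorem}

\begin{proof}
Write $A=\{\beta,\dots,\beta+k\}$. If $k=0$ or $\alpha\notin\Q$, this is Steenbrink's theorem. So let $k\ge1$
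and $\alpha\in\Q$. Put $q=p+\alpha+1-\beta$ and $\Lambda=[q-k-1,q]$. The assumption on $A$ says exactly that
$p\in\Lambda$. By Lemma~\ref{lem:TS}, the sum of the numbers $r(A)$ over the singular points of $f_t^{-1}(0)$
is the number of strings of $V(t)_1$ containing $[q-k,q]$.

By (D2), $H(t)_1/\ker N$ embeds in $V(t)_1$, and $N$ vanishes on the cokernel. On the first two spaces $N$ is
Lefschetz with center $m+1$, so the same is true on the cokernel. The multiplicities in
Lemma~\ref{lem:strings}(a) are additive, and every string of the cokernel is a single point. Hence $V(t)_1$
and $H(t)_1/\ker N$ have the same strings with at least two points. The strings of $H(t)_1/\ker N$ are those of
$H(t)_1$ with their lowest point removed. So the sum of the numbers $r(A)$ is the number of strings of $H(t)_1$
containing $\Lambda$. Adding \eqref{eq:count}, we get for all small $t$, including $t=0$,
\begin{equation}\label{eq:count2}
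\sum_i\nu_{\alpha,A}(f_t,x_i)=h-\big|\{\text{strings of $H(t)_1$ containing $p$ but not $\Lambda$}\}\big|.
\end{equation}

For small $t\ne0$, the strings of $H(t)_1$ are those of $(H^\circ,N_2)$. Indeed, for each $e$ and $b$ the rank
of $N_2^e\colon\Gr^b\to\Gr^{b-e}$, taken with respect to $\HF(t_1,0)$ on $H^\circ$, is lower semicontinuous in
$t_1$. For every $t_1$, including $0$, the operator $N_2^e$ is a morphism of MHS up to twist. So the sum of
these ranks over $b$ is the rank of $N_2^e$, which is constant. Hence each rank is constant.

By (D3) and \eqref{eq:embed}, Lemma~\ref{lem:strings}(b) applies to $I\subset H^\circ$. By \eqref{eq:zero},
the list in that lemma is the list of strings of $H(0)_1$. So each string of $H(0)_1$ is a union of strings of
$H(t)_1$, and no string is used twice. If a string of $H(0)_1$ contains $p$ but not $\Lambda$, then one of its
pieces contains $p$, and this piece does not contain $\Lambda$. Thus the number subtracted in
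\eqref{eq:count2} is at least as large for $t\ne0$ as for $t=0$.
\end{proof}

\subsection{Semicontinuity of the spectrum at infinity in families}\label{ss:family}
Let $\mathcal P$ be the variety of non-constant polynomials in $n+1$ variables of degree at most a fixed number.

\begin{theorem}\label{thm:family}
Let $\alpha\in\R$, and let $A$ be one of $\{\alpha\}$, $\{\alpha+1\}$, $\{\alpha,\alpha+1\}$. Then
$\nu^\infty_{\alpha,A}$ is lower semicontinuous on $\mathcal P$ in the Zariski topology. In particular, for any
continuous family $F_t$ of non-constant polynomials of bounded degree and all small $t$,
\[\nu^\infty_{\alpha,A}(F_t)\ \ge\ \nu^\infty_{\alpha,A}(F_0).\]
\end{theorem}

\begin{proof}
By generic local triviality, only finitely many eigenvalues of monodromies at infinity occur on $\mathcal P$.
So all spectral numbers have a common denominator. If $\alpha\notin\Q$ or $A=\{\alpha\}$, then
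$\nu^\infty_{\alpha,A}=\nu^\infty_{\alpha',\{\alpha'+1\}}$ on $\mathcal P$ for a rational $\alpha'$ slightly
smaller than $\alpha$. By Proposition~\ref{prop:EK}, it is therefore enough to treat the functions
$\dim\Gr^pE$ and $\dim\Gr^pK$ for rational $\alpha$.

Let $S$ be an irreducible variety mapping to $\mathcal P$, and let $G_t$, $t\in S$, be the polynomials of
\ref{ss:basic}. On a dense open set $\Omega\subset S\times\CC$ the groups $H^m(G_t^{-1}(c))$ form an admissible
variation $\me$. After shrinking $S$, the projection $\pi\colon\Omega\to S$ is a locally trivial fibration, and
the coinvariants along its fibers form the variation $R^2\pi_!\me(1)$. The kernel $\mk$ of
$\me\to\pi^*R^2\pi_!\me(1)$ is a subvariation whose $\chi$-eigenspace has the fibers $K$. So our two functions
are constant on a dense open subset of $S$. By noetherian induction they are constructible on $\mathcal P$.
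Thus it suffices to compare their values at a point $0$ of a smooth affine curve $S$ with their generic values.
We may assume that $t$ is a function on $S$ whose divisor is the point $0$.

We use the variation morphism, as in \cite[\S3]{NS}. Let $\Phi\colon S\times\CC^{m+1}\to S\times\CC$ be given by
$(t,y)\mapsto(t,G_t(y))$. Put $\mm=\mh^0\Phi_*\Q[m+2]$, and let $\iota$ be the inclusion of $\{0\}\times\CC$. The
source of $\Phi$ is smooth over $S$, so base change gives
\[\iota^!\Phi_*\Q[m+2]=G_{0*}\Q[m+1](-1)[-1].\]
The complex $\Phi_*\Q[m+2]$ has no cohomology in positive degrees, and $\iota^!$ of a module lies in degrees $0$
and $1$. Taking $\mh^1$, we obtain $\mh^1\iota^!\mm=M_{G_0}(-1)$. On the other hand, $\mh^1\iota^!\mm$ is the
cokernel of $\var\colon\varphi_{t,1}\mm\to\psi_{t,1}\mm(-1)$, by \cite[2.24]{Sa}. So there is an equivariant
surjection $\psi_{t,1}\mm\to M_{G_0}$.

Outside a finite subset of $\{0\}\times\CC$, this gives a surjection of variations
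$(\psi_{t,1}\me)_\chi\to E_0$, where $E_0$ and $K_0$ denote the variations attached to $F_0$. Nearby cycles
preserve the dimensions of the spaces $\Gr^p$, and $\psi_{t,1}$ is a direct summand of $\psi_t$. Hence
$\dim\Gr^pE_0\le\dim\Gr^p\me_\chi$.

The variation $\me/\mk$ is pulled back from $S$, so $\psi_{t,1}(\me/\mk)$ has trivial monodromy in $c$. The
quotient of $E_0$ by the image of $(\psi_{t,1}\mk)_\chi$ is therefore constant. Thus this image contains $K_0$,
and $\dim\Gr^pK_0\le\dim\Gr^p\mk_\chi$.
\end{proof}

\subsection{The spectrum at infinity and the singular points of a fiber}\label{ss:fiber}
Let $F\colon\CC^{n+1}\to\CC$ be a non-constant polynomial, and let $x_i$ be isolated critical points of $F$ lying
on one fiber $F^{-1}(c_0)$. This fiber may be reducible, irregular at infinity, or have further non-isolated
singularities.

\begin{theorem}\label{thm:fiber}
Let $\alpha\in\R$, and let $A$ be one of $\{\alpha\}$, $\{\alpha+1\}$, $\{\alpha,\alpha+1\}$. Then
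\[\nu^\infty_{\alpha,A}(F)\ \ge\ \sum_i\nu_{\alpha,A}(F-c_0,x_i).\]
\end{theorem}

\begin{proof}
As before, we may assume that $\alpha\in\Q$ and $A\ne\{\alpha\}$. The points $x_i$ give isolated critical points
of $G$. Let $V$ be the $\chi$-eigenspace of the direct sum of their vanishing cohomologies.

Factor $G$ as an open embedding $\iota$ followed by a proper map $\overline G$. Vanishing cycles commute with
$\overline G_*$ and with $\mh^0$, so
\[\varphi_{c_0}M_G=H^0\big(\overline G^{-1}(c_0),\ \varphi_{\overline G-c_0}\,\iota_*\Q[m+1]\big).\]
Our critical points are isolated in the support of the coefficient complex. Hence $V$ is a direct summand of
$(\varphi_{c_0}M_G)_\chi$. By Lemma~\ref{lem:acyclic} for $G$, the limit of $E$ for $c\to c_0$ maps onto $V$. This
map is a morphism of MHS commuting with the monodromy $T$ around $c_0$. The limit of $K$ contains $\im(T-1)$, so its
image contains $\im(T-1|_V)$. Therefore
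\[\dim\Gr^pE\ge\dim\Gr^pV,\qquad\dim\Gr^pK\ge\dim\Gr^p\im(T-1|_V).\]
Proposition~\ref{prop:EK} and Lemma~\ref{lem:TS} conclude the proof.
\end{proof}

\begin{corollary}\label{cor:openinf}
Suppose that $r^\infty(\{\alpha,\alpha+1\})=0$ for $F$. This holds if $\alpha$ or $\alpha+1$ is not in
$Sp_\infty(F)$, or if the monodromy at infinity is semisimple. Then
\[|Sp_\infty(F)\cap(\alpha,\alpha+1)|\ \ge\ \sum_i|Sp(F-c_0,x_i)\cap(\alpha,\alpha+1)|.\]
Likewise, if the assumption holds for the members $F_t$, $t\ne0$, of a family as in Theorem~\ref{thm:family}, then
for small $t$
\[|Sp_\infty(F_t)\cap(\alpha,\alpha+1)|\ \ge\ |Sp_\infty(F_0)\cap(\alpha,\alpha+1)|.\]
\end{corollary}

Let $n=1$ and $x\in[0,1]$. The assumption of the corollary is automatic for $\alpha=x\pm1$. For $\alpha=x$ it follows
from the hypotheses of \cite[Theorems 4.2.1 and 4.3.1]{BN}; in the second case one uses \cite[Theorem 3.5.1]{BN}. So
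the inequalities for the Hodge spectrum in these two theorems hold without $\Irr$, both for $Sp\cap(x,x+1)$ and for
$Sp\setminus[x,x+1]$.

\begin{remark}
The assumption in Corollary~\ref{cor:openinf} cannot be dropped, even for tame polynomials in two variables. In
\ref{ss:example}, the interval $(\frac12,\frac32)$ contains one spectral number of $F$ at infinity, but two spectral
numbers of the cusp of $F^{-1}(3)$ and two of $Sp_\infty(F_0)$. For $\alpha=\frac12$ and $A=\{\frac12,\frac32\}$,
Theorems~\ref{thm:family} and \ref{thm:fiber} are equalities in this example. Any segment which meets
$\{\frac12,\frac32\}$ without being contained in it has $r^\infty(A)=0$, so both inequalities fail for it. Thus no
other segment from Theorem~\ref{thm:blocks} can be admitted in the global theorems.
\end{remark}

\subsection{The regular link at infinity of a plane curve}\label{ss:link}
Theorem 4.3.1 of \cite{BN} contains a further inequality, for the spectrum $Sp_{\HVS}(\reg)\subset Sp_\infty(F)$
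defined by the Seifert form of the regular link at infinity $\reg$. The term $\Irr$ can be removed from it too. Let
$n=1$ and assume, as in \cite{BN}, that the generic fiber of $F$ is connected. Let $\Delta^h$ be the first non-zero
Alexander polynomial of $\reg$, and keep the notation of \ref{ss:fiber}.

\begin{proposition}
If $x\in(0,1)$ and $\zeta=e^{2\pi ix}$ is not a root of $\Delta^h$, then
\[|Sp_{\HVS}(\reg)\cap(x,x+1)|\ \ge\ \sum_i|Sp(F-c_0,x_i)\cap(x,x+1)|.\]
The same holds for $Sp\setminus[x,x+1]$.
\end{proposition}

\begin{proof}
A small change of $x$ preserves the left hand side and does not decrease the right hand side. So we may assume that
$x=j/d$, and that $\zeta$ is not an eigenvalue of the local monodromies either.

Take a generic $c$ close to $c_0$, and let $X$ be the part of $\{F+z^d=c\}$ lying over a large ball in $\CC^2$. It is
the $d$-fold cover of the ball branched along a surface bounded by $\reg$. By \cite{Vi}, the intersection form on the
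$\zeta$-eigenspace of $H_2(X,\CC)$ has the Tristram--Levine signature $\sigma(\zeta)$ of $\reg$ as its signature. By
Proposition~\ref{prop:EK}, summed over the Hodge degrees, the dimension of this eigenspace is the first Betti number of
$F^{-1}(c)$. This equals $\deg\Delta^h+\Irr$ by \cite[Corollary 3.4.5]{BN}. We have $H_1(X,\CC)=0$ by the join theorem
\cite{Ne}. So the radical of the form is the $\zeta$-eigenspace of $H_2(\partial X,\CC)$. Its dimension is the nullity
of $\reg$ at $\zeta$, which is $\Irr$.

The negative and positive indices of the form are therefore $\frac12(\deg\Delta^h\mp\sigma(\zeta))$. By
\cite[Corollary 2.4.6]{BN}, they are equal to $|Sp_{\HVS}(\reg)\cap(x,x+1)|$ and $|Sp_{\HVS}(\reg)\setminus[x,x+1]|$.
The same description applies to the Milnor fibers of $F+z^d$ at the points $(x_i,0)$. These Milnor fibers are disjointly
embedded in $X$, so the orthogonal sum of their intersection forms maps isometrically to that of $X$. An isometric map is
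injective on a definite subspace, which gives both inequalities.
\end{proof}

\end{document}
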